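\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\VV{\mathbb{V}}
\def\cC{\mathcal{C}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cV{\mathcal{V}}
\def\fe{\mathfrak{e}}
\def\ba{\mathbf{a}}
\def\CZhat{\widehat{\cC}_\Z}
\def\CZ{{\cC}_\Z}
\def\conn{\mathbin{\#}}
\def\co{\colon}
\def\red{/\!\!/}
\def\cn{\mathrm{conn}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title{Homology concordance and an infinite torsion summand}
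\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\CZhat$ be the homology concordance group of knots in homology spheres that bound homology balls, and let $\CZ$ be the subgroup of knots in $S^3$. We prove that $\CZhat/\CZ$ has a direct summand isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$. The generators are null-homotopic, topologically homology slice knots in a single $3$-manifold. We detect them by counting flat $U(2)$ and $U(3)$ connections, and we split them off with homomorphisms built from weighted linking forms. The same algebra shows that the concordance group of topologically slice knots in $S^3$ has a $(\Z/2)^\infty$ summand, as conjectured by Hedden, Kim and Livingston.
\end{abstract}

\maketitle

\section{Introduction}

Oriented knots $K_0\subset Y_0$ and $K_1\subset Y_1$ in oriented integer homology spheres are \emph{homology concordant} when some smooth homology cobordism from $Y_0$ to $Y_1$ contains a smooth annulus joining them. The classes of pairs $(Y,K)$ with $Y$ bounding a homology ball form an abelian group $\CZhat$ under connected sum. Inversion reverses the orientations of both $Y$ and $K$. Knots in $S^3$ form a subgroup $\CZ$, and $(Y,K)$ vanishes in $\CZhat/\CZ$ exactly when $K$ bounds a piecewise-linear disk in some homology ball.

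A.~Levine \cite{Lev} proved that $\CZhat/\CZ$ is nontrivial. Hom, Levine and Lidman \cite{HLL} showed that it is infinitely generated and contains $\Z$, and Zhou \cite{Zhou} found a $\Z^\infty$ subgroup. Dai, Hom, Stoffregen and Truong \cite{DHST} proved that this subgroup is a summand. Zhou \cite{Zhou2} then produced a $\Z^\infty$ summand from knots in the boundary of a single contractible manifold. The homomorphisms behind these summands factor through a totally ordered group, so they vanish on torsion. To our knowledge, no nontrivial element of finite order in $\CZhat/\CZ$ was known. We prove the following.

\begin{theorem}\label{thm:main}
$\CZhat/\CZ$ has a direct summand isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$.
\end{theorem}

The generators can be chosen to have several further properties. Let $P$ be the Poincar\'e homology sphere, and let $\psi\co\CZhat\to\widehat\cC_{\Z,\mathrm{top}}$ be the natural map to the locally flat version of the group.

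\begin{theorem}\label{thm:family}
There are knots $K_1,K_2,\dots$ in $P\conn -P$ such that:
\begin{enumerate}
\item each $K_i$ is null-homotopic in $P\conn -P$ and lies in $\ker\psi$;
\item the subgroup $\Lambda\subset\CZhat$ that they generate is the direct sum of the cyclic groups $\langle K_i\rangle$, which are infinite for $i$ odd and of order two for $i$ even;
\item there is a homomorphism $\CZhat\to\Lambda$ that is the identity on $\Lambda$ and vanishes on every knot in the boundary of a smooth contractible $4$-manifold.
\end{enumerate}
\end{theorem}

Since $S^3$ bounds a ball, Theorem \ref{thm:family} implies Theorem \ref{thm:main}. It also shows that $\Lambda$ is a summand of $\ker\psi$, which strengthens the topologically slice refinement in \cite{Zhou}.

The proof has an algebraic part and a gauge-theoretic part. The algebraic part concerns linking forms equipped with a function to a rational vector space. We show that each such form has a canonical smallest representative in its Witt class, the \emph{connected form}. Counting its indecomposable summands gives homomorphisms to $\Z$ and to $\Z/2$ (Theorem \ref{thm:hom}).

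This also has a consequence for the classical smooth concordance group $\cC$. Hedden, Kim and Livingston \cite{HKL} found a $(\Z/2)^\infty$ subgroup of the group $\cC_{TS}\subset\cC$ of topologically slice knots, and conjectured in their introduction that $\cC_{TS}$ has such a summand.

\begin{theorem}\label{thm:HKL}
$\cC_{TS}$ contains a subgroup isomorphic to $(\Z/2)^\infty$ that is a direct summand of $\cC$, and hence of $\cC_{TS}$.
\end{theorem}

The gauge-theoretic part shows that our homomorphisms are nonzero on the $K_i$. The defining $SU(2)$ representation of $\pi_1(P)$ extends over any homology cobordism from $P$ to itself, with odd multiplicity. We use this parity to bound signatures twisted by the tensor product of that representation with a Casson--Gordon character.

\begin{remark}
Several ideas are borrowed. The genus one amphichiral pattern is the one used in \cite{Liv,HKL}. Witt groups of forms decorated by Casson--Gordon invariants go back to Gilmer \cite{Gil}. The connected form is modelled on the connected complexes of \cite{HHL,Zhou}, and counting pieces of a canonical representative is the strategy of \cite{DHST}. That representations are forced to extend is due to Taubes \cite{Tau}; see also \cite{Fur,Fro,Dae}. A remark of Levine and Lidman in \cite{Dae} applies this to homotopically essential knots in $P\conn-P$. Moduli spaces of flat connections were used to constrain abelian twisted signatures by Fintushel and Stern, Mati\'c, and Ruberman \cite{FS,Mat,Rub}, and Lemma \ref{lem:U3} is a higher rank version of their argument.
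\end{remark}

\begin{remark}
We do not decide whether $\CZhat/\CZ$ has torsion of order greater than two, or torsion represented in the boundary of a contractible manifold.
\end{remark}

\subsection*{Organization}
Section \ref{sec:alg} constructs the connected form. Section \ref{sec:inv} turns it into concordance homomorphisms and proves Theorem \ref{thm:HKL}. Section \ref{sec:knots} describes the knots and deduces Theorem \ref{thm:family} from an obstruction, Theorem \ref{thm:obs}. Section \ref{sec:gauge} develops the count of flat connections, and Section \ref{sec:proof} proves the obstruction. Manifolds are smooth unless we say otherwise, and a character is a homomorphism to $U(1)$.

\section{The connected linking form}\label{sec:alg}

Fix a $\Q$-vector space $\VV$.

\begin{definition}
A \emph{weighted form} is a triple $x=(H,\lambda,\delta)$, where $H$ is a finite abelian group, $\lambda\co H\times H\to\Q/\Z$ is a nonsingular symmetric pairing, and the \emph{weight} $\delta\co H\to\VV$ is any function with $\delta(0)=0$. The sum $x\oplus y$ is the orthogonal sum with weight $\delta(h)+\delta'(h')$, and $-x=(H,-\lambda,-\delta)$. We call $x$ \emph{null} if $\delta$ vanishes on a metabolizer, that is, on a subgroup $L$ with $L=L^\perp$.
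\end{definition}

A subgroup $I\subset H$ is \emph{admissible} if $I\subset I^\perp$ and $\delta(h+i)=\delta(h)$ for all $h\in I^\perp$ and $i\in I$. Then $I^\perp/I$ inherits a weighted form $x\red I$. The admissible subgroups of $x\red I$ correspond to those of $x$ that contain $I$. We call $x$ \emph{reduced} if $0$ is its only admissible subgroup. Thus $x\red I$ is reduced when $I$ is a maximal admissible subgroup. A summand of a reduced form is reduced.

\begin{lemma}\label{lem:null}
If $x$ is null and $I$ is admissible, then $x\red I$ is null.
\end{lemma}

\begin{proof}
Let $\delta$ vanish on $L=L^\perp$, and put $L'=(L\cap I^\perp)+I$. Then $L'^\perp=(L+I)\cap I^\perp=L'$, and $\delta$ vanishes on $L'$ by admissibility.
\end{proof}

The next lemma says that two reduced forms can cancel only along a common summand.

\begin{lemma}\label{lem:cancel}
Let $x$ and $y$ be reduced, and let $I$ be admissible in $x\oplus y$. Then there are decompositions $x\cong x'\oplus w$ and $y\cong y'\oplus -w$ with $(x\oplus y)\red I\cong x'\oplus y'$.
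\end{lemma}

\begin{proof}
Write $x=(H,\lambda,\delta)$ and $y=(H',\lambda',\delta')$. Let $A$ be the projection of $I$ to $H$, and let $I_0=I\cap H$. We take the complements $A^\perp$ and $I_0^\perp$ inside $H$. Then $I^\perp\cap H=A^\perp$, and the projection of $I^\perp$ to $H$ is $I_0^\perp$. Put $R=A\cap A^\perp$, so that $I_0\subset R$.

Take $h\in I_0^\perp$, $a\in A$ and $b\in A^\perp$. Choose $(h,h')\in I^\perp$ and $(a,a')\in I$. Then $(h+b,h')\in I^\perp$ as well, and admissibility gives
\begin{equation}\label{eq:diff}
\delta(h+a)-\delta(h)=\delta'(h')-\delta'(h'+a')=\delta(h+a+b)-\delta(h+b).
\end{equation}
Now let $a=b\in R$ and $h\in R^\perp\subset I_0^\perp$. By \eqref{eq:diff}, the sequence $k\mapsto\delta(h+ka)$ is an arithmetic progression. It is periodic and $\VV$ is torsion-free, so it is constant. Hence $R$ is admissible in $x$, and $R=0$.

It follows that $I_0=0$ and $H=A\oplus A^\perp$. Equation \eqref{eq:diff} with $h=0$ shows that this is a splitting of weighted forms. In the same way $y$ splits along the projection $A'$ of $I$ to $H'$, and $I\cap H'=0$. So $I$ is the graph of an isomorphism $A\to A'$. This isomorphism negates the pairing and the weight, because both vanish on $I$. Finally, $I^\perp=I\oplus A^\perp\oplus A'^\perp$.
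\end{proof}

\begin{definition}
The \emph{connected form} of $x$ is $x_\cn=x\red I$, where $I$ is a maximal admissible subgroup.
\end{definition}

\begin{proposition}\label{prop:conn}
The isomorphism class of $x_\cn$ does not depend on $I$. If $x\oplus -y$ is null, then $x_\cn\cong y_\cn$.
\end{proposition}

\begin{proof}
Suppose $x\oplus-y$ is null, and choose any maximal admissible subgroups of $x$ and $y$. By Lemma \ref{lem:null}, $x_\cn\oplus-y_\cn$ is null. A metabolizer with zero weight is admissible and has zero quotient, so Lemma \ref{lem:cancel} gives $x_\cn\cong y_\cn$. The first claim is the case $y=x$, in which the diagonal shows that $x\oplus-x$ is null.
\end{proof}

Call a weighted form $\fe$ \emph{prime} if it is reduced, is not a sum of two nonzero forms, and has weight not identically zero. For such $\fe$, let $m_\fe(x)$ be the number of subgroups $E\subset H$ with $x=x|_E\oplus x|_{E^\perp}$ and $x|_E\cong\fe$.

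\begin{lemma}\label{lem:count}
$m_\fe(x\oplus y)=m_\fe(x)+m_\fe(y)$.
\end{lemma}

\begin{proof}
Expand $\delta(h)=\sum_{\eta\in H}c_\eta\, e^{2\pi i\lambda(\eta,h)}$ with $c_\eta\in\VV\otimes\C$, and let $S(x)$ be the set of $\eta\ne0$ with $c_\eta\neq0$. Then $S(x\oplus y)=S(x)\cup S(y)$.

Let $G$ be the subgroup generated by $S(\fe)$; it is nonzero. The weight of $\fe$ is invariant under translation by $G^\perp$. So $G\cap G^\perp$ is admissible and therefore zero, and $\fe$ splits as $G\oplus G^\perp$. As $\fe$ is indecomposable, $S(\fe)$ generates the whole group.

Now let $E\subset H\oplus H'$ be counted by $m_\fe(x\oplus y)$. It is generated by a subset of $S(x\oplus y)\subset H\cup H'$, so $E=(E\cap H)\oplus(E\cap H')$. This is a splitting of weighted forms, so $E$ lies in $H$ or in $H'$. A subgroup of $H$ splits off $x\oplus y$ if and only if it splits off $x$, and likewise for $H'$.
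\end{proof}

For a prime form $\fe$, define
\[
\varphi_\fe(x)=\begin{cases}
m_\fe(x_\cn)-m_{-\fe}(x_\cn)\ \in\Z&\text{if }\fe\not\cong-\fe,\\
m_\fe(x_\cn)\bmod 2\ \in\Z/2&\text{if }\fe\cong-\fe.
\end{cases}
\]
Note that $\varphi_\fe(\fe)=1$.

\begin{theorem}\label{thm:hom}
The functions $\varphi_\fe$ have the following properties.
\begin{enumerate}
\item If $x\oplus-y$ is null, then $\varphi_\fe(x)=\varphi_\fe(y)$.
\item $\varphi_\fe(x\oplus y)=\varphi_\fe(x)+\varphi_\fe(y)$.
\item $\varphi_\fe(x)=0$ if $x$ has zero weight, or if the order of the group of $\fe$ does not divide that of $x$.
\item If $x_\cn$ has nonzero weight, then $\varphi_\fe(x)\neq0$ for some $\fe$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Proposition \ref{prop:conn}, and (3) is immediate. For (2), the connected form of $x\oplus y$ is that of $x_\cn\oplus y_\cn$. By Lemma \ref{lem:cancel} it is obtained by deleting a summand $w\oplus-w$. Since $m_\fe(-w)=m_{-\fe}(w)$, this summand contributes zero, and Lemma \ref{lem:count} finishes the proof.

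For (4), write $x_\cn=\fe\oplus z$ with $\fe$ prime. The form $\fe\oplus-\fe$ is not reduced, so $m_{-\fe}(z)=0$. Hence $\varphi_\fe(x)\ne0$.
\end{proof}

\section{Concordance invariants from weighted forms}\label{sec:inv}

Write $\Sigma(Y,K)$ for the double cover of $Y$ branched along $K$. If $(W,A)$ is a homology concordance, its branched double cover $\Sigma(W,A)$ is a $\Z/2$-homology cobordism. The image of its second cohomology is a metabolizer for the linking form of its boundary \cite{CG}. Equivalently, the characters of the boundary that extend over $\Sigma(W,A)$ form a metabolizer.

\subsection{Correction terms}

\begin{proof}[Proof of Theorem \ref{thm:HKL}]
For $K\subset S^3$, let $x(K)$ be the linking form on $H^2(\Sigma(S^3,K))$ with weight $z\mapsto d(\mathfrak s_z)-d(\mathfrak s_0)\in\Q$. Here $\mathfrak s_z$ is the $\mathrm{Spin}^c$ structure with first Chern class $z$, and $d$ is the correction term. Correction terms are additive and are invariant under $\mathrm{Spin}^c$ rational homology cobordism \cite{OS}. By Theorem \ref{thm:hom}, each $\varphi_\fe\circ x$ is a homomorphism on $\cC$.

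In \cite[Section 3]{HKL}, Hedden, Kim and Livingston construct infinitely many topologically slice knots $L_n$ of order two, with pairwise coprime determinants. They prove that $L_n$ is not slice by showing that $z\mapsto d(\mathfrak s_z)$ vanishes on no metabolizer. Since $2L_n$ is slice, $d(\mathfrak s_0)=0$. So their result says that $x(L_n)$ is not null.

The underlying linking form of $x(L_n)$ is metabolic. Hence so is that of $x(L_n)_\cn$, by Lemma \ref{lem:null} with zero weights. If $x(L_n)_\cn$ had zero weight, a metabolizer in it would be admissible. Then $x(L_n)_\cn=0$ and $x(L_n)$ would be null. So Theorem \ref{thm:hom}(4) gives a prime form $\fe_n$ with $\varphi_{\fe_n}(x(L_n))\ne0$.

As $L_n$ has order two, $\varphi_{\fe_n}$ takes values in $\Z/2$. By Theorem \ref{thm:hom}(3) and coprimality, it vanishes on $L_m$ for $m\neq n$, and only finitely many $\varphi_{\fe_n}$ are nonzero on any given knot. The resulting map $\cC\to\bigoplus_n\Z/2$ sends the $L_n$ to the standard basis.
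\end{proof}

\subsection{Knots with characters}
To study $\CZhat/\CZ$ we need a weight that vanishes for all knots in $S^3$. We use a tautological one.

Fix an odd prime $p$. Consider triples $(Y,K,\chi)$, where $Y$ bounds a homology ball and $\chi$ is a character of $H_1(\Sigma(Y,K))$ of $p$-power order. Two triples are \emph{concordant} if there is a homology concordance $(W,A)$ between the knots, together with a character of $H_1(\Sigma(W,A))$ of $p$-power order that extends the given ones. Concordance classes form an abelian group $\cG_p$ under connected sum, which is performed equivariantly on the covers. As usual, the product of the punctured pair with an interval shows that the inverse is obtained by reversing $Y$ and $K$.

Let $\cG_p^0$ be the subgroup of classes represented by a triple in which $Y$ bounds a contractible manifold. Set $\VV_p=(\cG_p/\cG_p^0)\otimes\Q$.

\begin{definition}
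Let $x_p(Y,K)$ be the group of characters of $H_1(\Sigma(Y,K))$ of $p$-power order, with its linking form and the weight
\[
\delta(\chi)=[Y,K,\chi]-[Y,K,1]\in\VV_p,
\]
where $1$ is the trivial character.
\end{definition}

\begin{proposition}\label{prop:hom}
For every prime form $\fe$ over $\VV_p$, the map $\varphi_\fe\circ x_p$ is a homomorphism on $\CZhat$. It vanishes on $(Y,K)$ if $Y$ bounds a contractible manifold, or if $p$ does not divide $\det K=|H_1(\Sigma(Y,K))|$.
\end{proposition}

\begin{proof}
By construction $x_p$ takes connected sums to sums. Given a concordance from $(Y_0,K_0)$ to $(Y_1,K_1)$, the pairs of characters that extend over its cover form a metabolizer of $x_p(Y_0,K_0)\oplus-x_p(Y_1,K_1)$. The weight vanishes on it by the definition of $\cG_p$. Now apply Theorem \ref{thm:hom}.
\end{proof}

\section{A family of knots in $P\conn-P$}\label{sec:knots}

Write $P=S^3/\Gamma$, where $\Gamma\subset SU(2)$ is the binary icosahedral group, and let $\alpha\co\Gamma\to SU(2)$ be the inclusion. The orientation of $P$ will be fixed in Lemma \ref{lem:cyl}; this section works for either one.

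For a unitary representation $\beta$ of rank $r$, we write $\sigma(Z;\beta)$ for the twisted signature of a $4$-manifold and $\rho(Y;\beta)$ for the Atiyah--Patodi--Singer invariant of a $3$-manifold. They satisfy \cite{APS}
\begin{equation}\label{eq:aps}
\rho(\partial Z;\beta)=r\sigma(Z)-\sigma(Z;\beta).
\end{equation}
In particular $\rho$ is additive under connected sum. For an orthogonal representation, such as the adjoint representation $\ad\alpha$, these symbols refer to the complexification.

Fix a prime $p\ge5$. Call a $p$th root of unity \emph{extreme} if it is one of the two closest to $-1$. Put $s(\zeta)=12$ if $\zeta$ is extreme, and $s(\zeta)=0$ otherwise.

\subsection{The companion}
Given a null-homotopic knot $J\subset P$, let $X^\pm$ be the cobordism obtained by attaching a $2$-handle along $J\subset\pm P$ with framing $-p$, and let $Q^\pm$ be its outgoing boundary. Then $\alpha$ extends over $X^\pm$ and restricts to an irreducible representation on $Q^\pm$. For a $p$th root of unity $\zeta$, we also write $\zeta$ for the character of $H_1(Q^\pm)=\Z/p$ with that value on the meridian of $J$.

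\begin{lemma}\label{lem:J}
There is a null-homotopic knot $J\subset P$ with Alexander polynomial $1$ such that the following hold for all $p$th roots of unity $\zeta\ne1$.
\begin{enumerate}
\item $H^*(Q^\pm;\ad\alpha)=0$ and $\rho(Q^\pm;\ad\alpha)=\pm\rho(P;\ad\alpha)$. The intersection form of $X^\pm$ twisted by $\ad\alpha$ is negative definite.
\item $H^*(Q^\pm;\zeta)=0$ and $\dim_\C H^1(Q^\pm;\alpha\otimes\zeta)=2$.
\item $\rho(Q^\pm;\alpha\otimes\zeta)-2\rho(Q^\pm;\zeta)=\pm\big(\rho(P;\alpha)+s(\zeta)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The traces of elements of $\Gamma$ include $2$, $1$ and the golden ratio. So the numbers $\nu=\sum_{g\in\Gamma}n_g\tr g$, with $n_g\in\Z$ and $\sum n_g=0$, are dense in $\R$. Choose one such that $\nu|1-\zeta|^2$ is greater than $1$ for extreme $\zeta$ and less than $1$ for all other $p$th roots of unity. Put $a=\sum n_g(g+g^{-1})\in\Z[\Gamma]$. Then $\alpha(a)$ is the scalar $\nu$.

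Let $O\subset P$ be an unknot, so $\pi_1(P- O)=\Gamma*\langle t\rangle$ with $t$ a meridian. Let $\gamma_1,\gamma_2,\gamma_3$ be an unlink split from $O$. Draw each $\gamma_i$ as the band sum of two oppositely oriented meridians of $O$ along a short band. It bounds a disk $\Delta_i$ made of the band and two meridian disks. Give it framing $+1$ relative to $\Delta_i$.

We now drag a finger of the band of $\gamma_i$ around a loop $g\in\Gamma$ and pass it through the same band. In the universal cover of $P-O$, a lift of $\gamma_i$ runs along one lift of the band and returns along its translate by $t$. So the move changes the equivariant self-linking of $\gamma_i$ by $\pm(1-t)(g+g^{-1})(1-t^{-1})$, and either sign can be arranged. The equivariant linking of distinct components stays zero. After finitely many moves, each $\gamma_i$ has self-linking
\[
\ell=1-(1-t)\,a\,(1-t^{-1}).
\]
The $\gamma_i$ are still null-homotopic in $P-O$, and the $\Delta_i$ are still disjoint embedded disks in $P$. Blowing down the $\gamma_i$ therefore returns $P$, and we let $J$ be the image of $O$. It is null-homotopic, because the trace of the surgeries has the same fundamental group as each of its ends. Sending $\Gamma$ to $1$ sends $\ell$ to $1$, so the Alexander module of $J$ is trivial.

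Let $Q_O=P\conn L$ be $-p$ surgery on $O$, where $L$ is a lens space. Handles attached along the $\gamma_i$ give a cobordism $E\simeq Q_O\vee S^2\vee S^2\vee S^2$ from $Q_O$ to $Q^+$. Its three spheres have equivariant intersection matrix $\operatorname{diag}(\ell,\ell,\ell)$. Let $\beta$ be a rank $r$ unitary representation of $\pi_1(E)=\Gamma*\Z/p$ with $\beta(\ell)$ invertible. Then $H_2(E;\beta)\to H_2(E,Q^+;\beta)$ is onto. Together with \eqref{eq:aps}, this gives
\[
H_1(Q^+;\beta)\cong H_1(Q_O;\beta),\qquad \rho(Q^+;\beta)-\rho(Q_O;\beta)=3r-3\sign\beta(\ell).
\]
For $\beta=\ad\alpha$ and $\beta=\zeta$, the matrix $\beta(\ell)$ is the identity. For $\beta=\alpha\otimes\zeta$ it is the scalar $1-\nu|1-\zeta|^2$, so $3r-3\sign\beta(\ell)=s(\zeta)$. Since $P$ and $L$ have finite fundamental groups, Mayer--Vietoris shows that $H_1(Q_O;\beta)$ has dimension $0$, $0$ and $2$ in these three cases.

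This proves the claims about $Q^+$. The argument for $Q^-$ is the same, with $-P$ and $-\ell$ in place of $P$ and $\ell$. Finally, $H_2(X^\pm;\ad\alpha)$ has dimension $3$, and \eqref{eq:aps} gives $\sigma(X^\pm;\ad\alpha)=3\sigma(X^\pm)=-3$.
\end{proof}

\subsection{The pattern}
Remove from $P$ an open ball that meets $J$ in an unknotted arc, and call the result $P^\circ$. Mark four equally spaced points $1,2,3,4$ in order on the equator of $\partial P^\circ$, and let $D$ be the northern hemisphere. For $u\in\Z$, let $b_u\subset P^\circ$ be a band that follows $J$ and is attached along the arcs $12$ and $34$, such that $D\cup b_u$ is an annulus of framing $u$ in $P$.

Glue two copies of $P^\circ$ by the half-turn of $\partial P^\circ$ that fixes $1$ and $3$. With the orientation of the first copy, the result is $P\conn-P$. Place $D\cup b_u$ in the first copy and $b_v$ in the second. Their union is a genus one surface, with Seifert matrix $\left(\begin{smallmatrix}u&1\\0&-v\end{smallmatrix}\right)$ in a suitable basis. Let $K(u,v)$ be its boundary.

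The complement of this surface contains disjoint copies $N^+$ and $N^-$ of the exteriors of $J\subset P$ and $J\subset-P$. Their meridians $\mu_\pm$ are the meridians of the two bands. Let $K^O(u,v)\subset S^3$ be the knot obtained by the same construction from the unknot in $S^3$.

\begin{lemma}\label{lem:K}
Let $u,v>0$.
\begin{enumerate}
\item $-(P\conn-P,K(u,v))\cong(P\conn-P,K(v,u))$, by a map exchanging $N^+$ and $N^-$. The same holds for $K^O$.
\item $H_1(\Sigma(P\conn-P,K(u,v)))$ is cyclic of order $4uv+1$. It is generated by each of two lifts $\tilde\mu_\pm$ of $\mu_\pm$, and $\tilde\mu_-=-2u\,\tilde\mu_+$.
\item $K(u,v)$ is null-homotopic, and it is topologically homology concordant to $K^O(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The knot consists of the four long edges of the bands. It runs $1\to4\to3\to2\to1$, alternately in the first and second copies. Exchanging the copies reverses the ambient orientation, fixes $1$ and $3$, and swaps $2$ and $4$. So it takes $K(u,v)$ to the reverse of $K(v,u)$, which proves (1). Part (2) holds because the symmetrized Seifert matrix presents the homology of the cover.

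The knot is the commutator of the cores of the bands, and these are null-homotopic. By \cite[Theorem 11.7B]{FQ}, a knot with Alexander polynomial $1$ in a homology sphere bounds a locally flat disk in a contractible topological $4$-manifold. The exterior of such a disk for $J$ is a homology cobordism, relative to the boundary, from $N^+$ to the unknot exterior. Substitute it and its mirror for $N^\pm\times I$ in $(P\conn-P)\times I$. Then $K(u,v)\times I$ is the concordance required in (3).
\end{proof}

For a character $\chi$ of order $p$, put $\zeta_\pm(\chi)=\chi(\tilde\mu_\pm)\neq1$. The deck transformation inverts these numbers, so whether they are extreme does not depend on the lifts. We can now state the obstruction.

\begin{theorem}\label{thm:obs}
Let $(Y,K,\chi)$ be a connected sum of $n\geq1$ triples $(P\conn-P,K(u_i,v_i),\chi_i)$, where $u_i,v_i>p$ and $\chi_i$ has order $p$. Suppose that every $\zeta_+(\chi_i)$ is extreme and that no $\zeta_-(\chi_i)$ is extreme. Then $[Y,K,\chi]\notin\cG_p^0$.
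\end{theorem}

We first deduce the main results from it.

\begin{proof}[Proof of Theorem \ref{thm:family}]
For a prime $p\ge5$, choose $u,v>p$ such that $p$ divides $4uv+1$ exactly once and $2u\not\equiv\pm1\pmod p$. If $p\equiv1\pmod4$, take $u=v$ with $4u^2\equiv-1\pmod p$. If $p\equiv3\pmod 4$, take $u=p+1$ and $4v\equiv-1\pmod p$. If $p^2$ divides $4uv+1$, add $p$ to the chosen solution of the congruence.

The group of $\fe=x_p(P\conn-P,K(u,v))$ is then $\Z/p$. We claim that its weight is nonzero. Choose characters $\chi,\chi'$ with $\zeta_+(\chi)$ and $\zeta_-(\chi')$ extreme. Since $\zeta_-=\zeta_+^{-2u}$ and $2u\not\equiv\pm1$, neither $\zeta_-(\chi)$ nor $\zeta_+(\chi')$ is extreme. By Lemma \ref{lem:K}(1), every positive multiple of $[K(u,v),\chi]-[K(u,v),\chi']$ satisfies the hypotheses of Theorem \ref{thm:obs}. Hence $\delta(\chi)\neq\delta(\chi')$ in $\VV_p$.

A nonsingular form on $\Z/p$ has no nonzero isotropic subgroup, so $\fe$ is prime. If $p\equiv1\pmod4$, then $\fe\cong-\fe$ by Lemma \ref{lem:K}(1). If $p\equiv3\pmod4$, then $\fe\not\cong-\fe$, since $-1$ is not a square modulo $p$.

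Carry this out for primes $p_1,p_2,\dots\geq 5$ that are congruent to $3$ modulo $4$ for $i$ odd and to $1$ for $i$ even. Choose them inductively so that $p_i>4u_jv_j+1$ for all $j<i$. Using the companion $J$ belonging to $p_i$, put
\[
K_i=K(u_i,v_i)\conn-K^O(u_i,v_i),\qquad \Phi_i=\varphi_{\fe_i}\circ x_{p_i}\co\CZhat\to\Lambda_i,
\]
where $\Lambda_i$ is $\Z$ for $i$ odd and $\Z/2$ for $i$ even. Lemma \ref{lem:K} proves (1), and shows that $2K_i=0$ for $i$ even. So the $K_i$ define a homomorphism $\iota\co\bigoplus\Lambda_i\to\CZhat$.

By Proposition \ref{prop:hom}, $\Phi=(\Phi_i)$ takes values in $\bigoplus\Lambda_i$ and vanishes on knots in boundaries of contractible manifolds. Moreover $\Phi_j(K_j)=1$, and $\Phi_i(K_j)=0$ for $i>j$. Thus $\Phi\iota-\mathrm{id}$ is locally nilpotent, and $\Phi\iota$ is an automorphism. This proves (2), and $\iota(\Phi\iota)^{-1}\Phi$ is the homomorphism in (3).
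\end{proof}

\section{Counting flat connections}\label{sec:gauge}

\subsection{The degree modulo two}
Let $f$ be a smooth Fredholm section of index $d$ of a Hilbert bundle over a Hilbert manifold $\cB$, with compact zero set. Choose a finite-dimensional space $F$ of sections that spans the cokernel of the linearization at every zero. Near $f^{-1}(0)\times0$, the set
\[
N=\{(b,v)\in\cB\times F: f(b)=v(b)\}
\]
is a manifold of dimension $d+\dim F$. Let $\pi\co N\to F$ be the projection. When $d=0$, the \emph{degree} of $f$ is the parity of the number of preimages, near $\pi^{-1}(0)$, of a small regular value of $\pi$.

The degree depends only on $f$ near its zeros. It is multiplicative in products, it is invariant under homotopies with compact zero set, and it counts the zeros when they are transverse. See \cite{CMS} for this construction; orientations are not needed modulo two. The next lemma is a form of the classical fact that an involution of a closed manifold of positive dimension cannot have exactly one fixed point.

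\begin{lemma}\label{lem:loc}
Suppose $f$ is equivariant for an involution $\tau$. Suppose that the induced section of the invariant subbundle over $\cB^\tau$ has index $0$ at each zero and has degree $1$. Then $d\leq0$. If $d=0$, then $f$ has degree $1$.
\end{lemma}

\begin{proof}
Choose $F$ to be invariant, with eigenspaces $F_\pm$, and write $\pi=(\pi_+,\pi_-)$. The map $\pi_+\co N^\tau\to F_+$ computes the degree on the fixed set. Shrink $N$ to a relatively compact invariant neighborhood of $\pi^{-1}(0)$, and let $N'$ be the preimage of a small regular value of $\pi_+\co N\to F_+$. Then $N'$ is a manifold of dimension $d+\dim F_-$ with an odd number of fixed points. The map $\pi_-\co N'\to F_-$ is equivariant and has compact zero set.

Suppose $d\ge0$. Change $\pi_-$ near each fixed point to a linear surjection, in coordinates where $\tau=-1$. The action is free elsewhere, so a compactly supported equivariant perturbation makes $\pi_-$ transverse to zero. Its zero set is now a closed $d$-manifold carrying an involution with an odd number of fixed points.

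If $d=0$, this set has odd cardinality. If $d>0$, remove balls about the fixed points and divide by $\tau$. We get a compact manifold bounded by an odd number of copies of $\R P^{d-1}$. The class $w$ of the double cover is defined on the whole manifold, yet $w^{d-1}$ evaluates to $1$ on its boundary. This is impossible.
\end{proof}

\subsection{The moduli problem}
Let $Z$ be a compact connected oriented $4$-manifold with boundary components $Y_1,\dots,Y_k$, where $k\geq1$. Let $G$ be $SU(2)$ or a unitary group. A \emph{datum} $\ba$ consists of a flat $G$-connection $a_i$ on each $Y_i$. Attach cylindrical ends to $Z$, and fix $\epsilon>0$ small enough for all the problems considered below.

Consider connections $A$ on $G$-bundles that are identified on the ends with the bundles of the $a_i$, such that $e^{\epsilon t}(A-a_i)\in L^2_3$ and
\[
\kappa(A)=\frac1{8\pi^2}\int\tr(F_A\wedge F_A)=0.
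\]
Divide by the bundle isomorphisms $g$ that satisfy $e^{\epsilon t}\nabla_{a_i}g\in L^2_3$ on every end and tend to the identity on the first end. On the other ends the limit of $g$ may be any element of the stabilizer of $a_i$. The action is free, the quotient $\cB(Z,\ba)$ is a Hilbert manifold, and $A\mapsto F_A^+$ is a Fredholm section. This does not require the $a_i$ to be nondegenerate; see \cite[Section 7]{Tau}, \cite[Chapter 8]{MMR} and \cite[Chapters 3 and 4]{Don}.

Since $\kappa=0$, the zeros are flat. So the zero set is the compact space
\[
R(Z,\ba)=\{\varrho\co\pi_1(Z)\to G\ :\ \varrho|_{Y_1}=a_1,\ \varrho|_{Y_i}\text{ is conjugate to }a_i\text{ for }i>1\},
\]
where the base point lies in $Y_1$. The index at a zero $A$ is $\ind(\ad A)$, where for a flat orthogonal bundle $\cV$ of real rank $r$ the Atiyah--Patodi--Singer theorem gives
\begin{equation}\label{eq:ind}
\ind(\cV)=-\tfrac12\big(r\,e(Z)+\sigma(Z;\cV)\big)-\tfrac12(h^0+h^1)(\partial Z;\cV)+h^0(Y_1;\cV).
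\end{equation}
Here $e$ is the Euler characteristic and $h^i$ is the real dimension of $H^i$. By \eqref{eq:aps}, the index depends only on $Z$ and $\ba$. When it is zero we obtain $\deg(Z,\ba)\in\Z/2$, which is independent of the metric by homotopy invariance.

Call $Z$ \emph{definite} if $b_1(Z)=b^+(Z)=0$ and each $Y_i$ is a rational homology sphere. Then $e(Z)+\sigma(Z)=2-k$, so \eqref{eq:ind} becomes
\begin{equation}\label{eq:ind2}
\ind(\cV)=h^0(Y_1;\cV)-r+\tfrac12\sum_i\big(r+\rho-h^0-h^1\big)(Y_i;\cV).
\end{equation}
Components on which $\cV$ is trivial contribute nothing to the sum. For the trivial line bundle on a definite manifold, the linearized operator is invertible.

We need two applications of Lemma \ref{lem:loc}. In each, the involution acts linearly on the gauge slice at a fixed zero. The problem on the fixed set is therefore given locally by the invariant part of that slice.

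\begin{lemma}\label{lem:cover}
Let $\tilde Z\to Z$ be a double cover in which the preimage of $Y_1$ is connected. Let $\ba$ be a $U(2)$ datum with pullback $\tilde\ba$, both of index $0$. Suppose that every representation which equals $a_1$ on $Y_1$ and pulls back into $R(\tilde Z,\tilde\ba)$ lies in $R(Z,\ba)$. If $\deg(Z,\ba)=1$, then $\deg(\tilde Z,\tilde\ba)=1$.
\end{lemma}

\begin{proof}
Use the pulled-back metric, so that the deck transformation acts on the problem over $\tilde Z$. At a fixed point, the deck transformation lifts to a bundle map that preserves the connection and tends to the canonical lift on the first end. The square of this map is parallel with limit $1$, so it is the identity. Hence the connection descends to $Z$, uniquely, with limit $a_1$ on $Y_1$. By hypothesis the fixed zeros are exactly $R(Z,\ba)$. The invariant parts of their slices are the slices on $Z$. Now apply Lemma \ref{lem:loc}.
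\end{proof}

\begin{lemma}\label{lem:U3}
Let $Z$ be definite with $H_1(Z)$ of odd order. Let $\ba$ be a $U(2)$ datum of index $0$ and degree $1$, and let $\xi$ be a character of $H_1(Z)$. Suppose that every character which equals $\xi$ on $Y_1$, and is a summand of $a_i\oplus\xi$ on each $Y_i$, equals $\xi$ on all of $\partial Z$. Then $\ind(A\otimes\xi^{-1})\leq0$ for $A\in R(Z,\ba)$, where $A\otimes\xi^{-1}$ is regarded as a real bundle of rank $4$.
\end{lemma}

\begin{proof}
Consider the $U(3)$ datum $\ba\oplus\xi$. Since
\[
\ad(A\oplus\xi)=\ad A\oplus\R\oplus(A\otimes\xi^{-1}),
\]
its index is $\ind(A\otimes\xi^{-1})$. Let $\tau$ change the identification on the first end by $\operatorname{diag}(1,1,-1)$.

A fixed zero is a sum $A'\oplus\xi'$ with $A'=a_1$ and $\xi'=\xi$ on $Y_1$. By hypothesis $\xi'=\xi$ on $\partial Z$, and hence $A'\in R(Z,\ba)$. Near its zeros, the fixed problem is thus the product of the $U(2)$ problem for $\ba$ and the $U(1)$ problem for $\xi|_{\partial Z}$. The zeros of the latter are transverse of index $0$. They form a coset of a subgroup of the character group of $H_1(Z)$, so their number is odd. The fixed problem therefore has index $0$ and degree $1$, and Lemma \ref{lem:loc} applies.
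\end{proof}

\subsection{Nondegenerate $SU(2)$ data}
For the rest of this section $G=SU(2)$, the connection $a_1$ is irreducible, and each $a_i$ is nondegenerate, meaning that $H^1(Y_i;\ad a_i)=0$. Then $\cB(Z,\ba)$ is the usual configuration space of instanton Floer theory. We use the standard transversality, compactness and gluing theorems in this setting \cite[Chapters 4 and 5]{Don}, with compactly supported holonomy perturbations as in \cite[Section 3]{Kro}.

When $\kappa=0$, the energy of a perturbed solution tends to zero with the size of the perturbation. For small perturbations there is then no bubbling or breaking, and scaling the perturbation to zero is a homotopy with compact zero set. So $\deg(Z,\ba)$ is the parity of the moduli space for a small generic perturbation.

\begin{lemma}\label{lem:glue}
Let $X$ be either a $2$-handle cobordism from $Y_i$ to some $Y^+$, or a simply connected manifold with boundary $-Y_i$, in which case put $Y^+=\emptyset$. Suppose $a_i$ extends to a flat connection $B$ on $X$ that is nondegenerate on $Y^+$, and that the intersection form twisted by $\ad B$ is negative definite. Let $\ba'$ be the resulting datum on $Z\cup_{Y_i}X$. Then $\ba$ and $\ba'$ have the same index. If this index is zero, they have the same degree.
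\end{lemma}

\begin{proof}
The fundamental group of each boundary component of $X$ surjects onto $\pi_1(X)$. So $B$ is the only flat connection on $X$ with its restriction to $Y^+$, it has the same stabilizer as $a_i$, and $H^1(X;\ad B)=0$. Its obstruction space vanishes by definiteness. Additivity of the index now gives the first claim.

Insert a neck $[0,T]\times Y_i$, and use a small generic perturbation supported in $Z$. The energy of the solutions is small, uniformly in $T$. Every solution is therefore close to $B$ on $X$. Since $a_i$ is isolated among flat connections, it is also close to $a_i$ along the whole neck. As $T\to\infty$, the solutions converge to pairs consisting of $B$ and a perturbed solution on $Z$. Both are regular, and there is no gluing parameter because $B$ and $a_i$ have the same stabilizer. For large $T$, the gluing theorem gives a bijection between the two regular moduli spaces.
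\end{proof}

Write $\theta$ for the trivial connection. The following two lemmas are known to experts; compare \cite{Tau,Fur,Fro,Dae}. We include proofs of the versions we need.

\begin{lemma}\label{lem:cyl}
Give $P$ the round metric. Every nonflat finite energy instanton on $\R\times P$ has $\kappa\geq1/120$. Up to translation there is exactly one with $\kappa=1/120$, and it is regular of index $1$. For one orientation of $P$, which we fix from now on, it runs from $\theta$ to $\alpha$.
\end{lemma}

\begin{proof}
An instanton lifts to $\R\times S^3$ and extends to a $\Gamma$-invariant instanton on $S^4$ of charge $120\kappa$. The instantons of charge one are regular and form an open $5$-ball \cite[Chapter 3]{DK}. The fixed set of $\Gamma$ in this ball is a single orbit of dilations. The lift of the $\Gamma$-action to the bundle is unique, since $\Gamma$ has no nontrivial homomorphism to $\pm1$. The standard instanton lives on a half-spin bundle of $S^4$, and $\Gamma$ acts on its fibers over the two poles by $\theta$ and $\alpha$.
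\end{proof}

\begin{lemma}\label{lem:force}
Suppose $H_1(Z;\Z)=H_2(Z;\Z)=0$, that $Y_1,\dots,Y_n$ are copies of $P$, and that the remaining components $Y_{n+1},\dots,Y_{2n}$ are copies of $-P$. For $j>n$, let $\ba^j$ be $\alpha$ on $Y_1$ and $Y_j$, and $\theta$ elsewhere. Then $\deg(Z,\ba^j)=1$ for some $j$.
\end{lemma}

\begin{proof}
Each $\ba^j$ has index $0$ by \eqref{eq:ind2}. Consider the moduli space with $\kappa=1/120$, with limit $\alpha$ on $Y_1$, and with limit $\theta$ on the other ends. It contains no reducibles. For a small generic perturbation it is a manifold of dimension $-3+3+1=1$, by additivity of the index.

Since $\kappa<1$, there is no bubbling. By Lemma \ref{lem:cyl}, a broken limit consists of the instanton of that lemma on one end and a solution with $\kappa=0$ on $Z$. Its direction shows that it can break off only on $Y_1$ or on some $Y_j$ with $j>n$.

If it breaks off on $Y_1$, the solution on $Z$ has trivial limits and index $-3$, so it is reducible. As $H_1(Z)=0$ and $b^+(Z)=0$, the only such solution is the trivial connection, which is unobstructed. Its stabilizer absorbs the gluing parameter, so this case gives exactly one end. Breaking on $Y_j$ gives $\deg(Z,\ba^j)$ ends modulo two. The total number of ends is even, so $\sum_j\deg(Z,\ba^j)=1$.
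\end{proof}

\section{Proof of the obstruction}\label{sec:proof}

We now prove Theorem \ref{thm:obs}. Suppose that $(W,A)$ is a homology concordance from $(Y',K')$ to $(Y,K)$, that $Y'$ bounds a contractible manifold $C$, and that $\chi$ extends over $\Sigma(W,A)$ with $p$-power order. We will build a manifold that contradicts Lemma \ref{lem:U3}.

\subsection{Surgery on the concordance}
Let $W_A$ be the exterior of $A$, which has the homology of a circle, and let $\tilde W_A$ be its double cover. Half the linking number with $A$ is a surjection $\phi\co H_1(\tilde W_A)\to\Z$. For $\omega\in U(1)$, put $\xi=\chi\cdot\omega^\phi$.

We have $H_*(\tilde W_A;\xi)=0$ for all but finitely many $\omega$, by the following argument of \cite{CG}. Let $\eta\ne1$ be a root of unity of $p$-power order whose powers include the values of $\chi$. Form the chain complex twisted by $\chi\cdot t^\phi$ over $\Z[\eta][t^{\pm1}]$. Modulo $1-\eta$, it is the $\F_p$ chain complex of the infinite cyclic cover of $W_A$. That complex has finite-dimensional homology \cite{Mil}, so it is acyclic over $\F_p(t)$. A minor that is nonzero modulo $1-\eta$ is nonzero. Hence the original complex is acyclic over $\C(t)$, and so at all but finitely many values of $t$.

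Choose such an $\omega$ of odd prime order $m$. Let $W_m$ be the result of $-2m$ surgery along $A$. It is a homology cobordism from $Y'_m$ to $Y_m$, the $-2m$ surgeries on $K'$ and $K$. Its double cover $\tilde W_m$ is obtained from $\Sigma(W,A)$ by $-m$ surgery along the branch set. So $\tilde W_m$ is a rational homology cobordism between rational homology spheres, and $H_1(\tilde W_m)$ has odd order. The character $\xi$ extends over it and is nontrivial on the core of the surgery. Mayer--Vietoris gives
\begin{equation}\label{eq:acyclic}
H_*(\tilde W_m;\xi)=0.
\end{equation}

\subsection{Detaching the companions}
Let $S$ be the boundary connected sum of the genus one Seifert surfaces of the summands of $K$. Its complement contains the copies $N_1,\dots,N_n$ of $N^+$ and $N_{n+1},\dots,N_{2n}$ of $N^-$. Let $\mu_k,\lambda_k$ be the meridian and longitude on the torus $T_k=\partial N_k$. Each $N_k$ lifts to the double cover, and $\xi$ takes values $\zeta_k^{\pm1}\neq1$ on the two lifts of $\mu_k$. By hypothesis, $\zeta_k$ is extreme exactly when $k\le n$.

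For each $k$, glue $S^1\times D^2\times I$ to $W_m$ along a collar $T_k\times I\subset Y_m$, so that $\partial D^2$ goes to $\lambda_k-p\mu_k$. Call the result $Z'$. Each gluing consists of a $2$-handle attached along $\lambda_k-p\mu_k$ with the framing given by $T_k$, followed by a $3$-handle. We have
\[
\partial Z'=M\sqcup Q_1\sqcup\dots\sqcup Q_{2n}\sqcup-Y'_m.
\]
Here $Q_k$ is $Q^+$ for $k\le n$ and $Q^-$ for $k>n$. The manifold $M$ is $-2m$ surgery on the knot $K^\flat\subset S^3$ obtained by untying each band of $S$ and adding $p$ to its framing.

Let $Z$ be $Z'$ without the $3$-handle for $k=1$. We take $Y_1=Q_1\conn M$ as its first boundary component. Then $e(Z)=1$, and $Z$ is definite. The group $H_1(Z)=\Z/2m$ is generated by the meridian of $K$, which lies in $M$. Let $\tilde Z$ be the connected double cover. Its boundary consists of
\[
\tilde Y_1=Q_1\conn Q_1\conn\tilde M,\qquad\text{two copies of each $Q_k$ with $k>1$},\qquad-\tilde Y'_m.
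\]
Since $\zeta_k^p=1$, the character $\xi$ extends over $\tilde Z$.

\begin{lemma}\label{lem:top}
The manifold $\tilde Z$ is definite, and $H_1(\tilde Z)$ has odd order. Moreover $\sigma(\tilde Z;\xi)=0$, and $\tilde M$ and $\tilde Y'_m$ are acyclic for $\xi$.
\end{lemma}

\begin{proof}
The group $H_1(\tilde Z)$ is a quotient of $H_1(\tilde W_m)$, and the boundary components listed above are rational homology spheres. The intersection form of $\tilde Z$ is the linking matrix of the $4n$ lifted attaching curves. These curves miss a lift of $S$, so their linking matrix may be computed in $\Sigma(Y,K)$.

Let $E$ be $Y\times I$ with the $2n$ two-handles attached, so $\sigma(E)=-2n$. Let $\tilde E$ be its double cover branched along $K\times I$. It is enough to show that $\sigma(\tilde E)=-4n$. Add collars to $E$, and close up $K\times I$ by pushed-in copies of $S$ at both ends. The closed surface bounds $S\times I$, so by the $G$-signature theorem the double cover branched along it has signature $2\sigma(E)$. This cover is $\tilde E$ together with two caps. Up to sign, the intersection forms of the caps are the symmetrized Seifert forms of $K$ and $K^\flat$, as in \cite{KT}. These are sums of blocks
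\[
\begin{pmatrix}2u_i&1\\1&-2v_i\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}2(u_i+p)&1\\1&2(p-v_i)\end{pmatrix},
\]
which have signature zero because $u_i,v_i>p$. Hence $\sigma(\tilde E)=-4n$.

The lifts of the tori $T_k$ and of the solid tori glued to them are acyclic for $\xi$, since $\zeta_k\neq1$. By \eqref{eq:acyclic}, the double cover $\tilde Z'$ is acyclic. By duality, so is its boundary. Finally, $\tilde Z'$ is $\tilde Z$ with two $3$-handles attached, and these do not change the twisted signature.
\end{proof}

\subsection{An odd count}
For $j>n$, let $\ba$ be the datum on $Z$ that is $\alpha$ on $Q_1$ and $Q_j$, and is trivial on $M$ and on all the other components. It is nondegenerate by Lemma \ref{lem:J}(1). Put $\rho_0=\rho(P;\ad\alpha)$. By \eqref{eq:ind2}, the index of $\ba$ is
\[
-3+\tfrac12(3+\rho_0)+\tfrac12(3-\rho_0)=0.
\]
For the pullback $\tilde\ba$, Mayer--Vietoris gives $h^1(\tilde Y_1;\ad\alpha)=3$. So its index is
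\[
-3+\tfrac12(3+2\rho_0-3)+2\cdot\tfrac12(3-\rho_0)=0.
\]
Both indices remain zero when the structure group is enlarged to $U(2)$.

\begin{lemma}\label{lem:odd}
For some $j>n$, the $U(2)$ datum $\tilde\ba$ has $\deg(\tilde Z,\tilde\ba)=1$.
\end{lemma}

\begin{proof}
Let $C_m$ be $C$ with a $2$-handle attached along $K'$ with framing $-2m$. It is simply connected and negative definite. Sliding the handle along $A$ identifies $C_m\cup W_m$ with the homology ball $C\cup W$ together with a $2$-handle along $K$.

The other handles of $Z$ are attached away from $K$, so in $C_m\cup Z$ we may attach the handle along $K$ last. When $K$ is ignored, the $k$th $2$-handle is a $-p$ framed handle along $J$ in the $k$th summand $\pm P$ of $Y$. The attaching sphere of the $k$th $3$-handle is parallel to the sphere cutting off that summand, so we may attach the $3$-handles first. They turn $C\cup W$ into a manifold $Z_0$ that satisfies the hypotheses of Lemma \ref{lem:force}.

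Thus $C_m\cup Z$ is obtained from $Z_0$ by attaching $X^\pm$ to each boundary component $\pm P$, and then a $-2m$ framed handle along $K^\flat$, which lies in a ball in $Q_1$. Take $j$ from Lemma \ref{lem:force}. Lemma \ref{lem:glue} applies to each of these attachments; where the connection is $\alpha$, this uses Lemma \ref{lem:J}(1). It also applies to the attachment of $C_m$ to $Z$. We conclude that $\deg(Z,\ba)=1$ for the group $SU(2)$.

Since $H_1(Y_1)$ surjects onto $H_1(Z)$, every flat $U(2)$ connection with datum $\ba$ has trivial determinant. So near its zeros, the $U(2)$ problem is the product of the $SU(2)$ problem with the invertible linear equation for the trace. Hence $\deg(Z,\ba)=1$ for $U(2)$ as well.

It remains to check the hypothesis of Lemma \ref{lem:cover}. Let $\varrho$ equal $a_1$ on $Y_1$ and pull back into $R(\tilde Z,\tilde\ba)$. The cover is trivial over each $Q_k$, so $\varrho$ has the right restriction there. On $Y'_m$, it is trivial on the subgroup of index two. It is also trivial on the meridian of $K'$, which is freely homotopic to the meridian of $K$ in $M$. So $\varrho$ is trivial on $Y_m'$, as required.
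\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Take $j$ from Lemma \ref{lem:odd}. We check the remaining hypothesis of Lemma \ref{lem:U3} for $(\tilde Z,\tilde\ba,\xi)$. Let $\xi'$ be a character that equals $\xi$ on $\tilde Y_1$ and is a summand of $\tilde\ba\oplus\xi$ on each boundary component. On the copies of $Q_j$ we have $\xi'=\xi$, because $\alpha$ is irreducible.

On each remaining component, $\xi'$ is either $\xi$ or trivial. Such a component contains a loop on which $\xi\ne1$ and which is homologous in $\tilde Z$ to a loop in $\tilde Y_1$. On a copy of $Q_k$, take the lift of $\mu_k$, which can be pushed to either side of the lift of $T_k$. On $\tilde Y'_m$, take the lift of twice the meridian. So $\xi'$ is nontrivial there, and $\xi'=\xi$ on $\partial\tilde Z$.

Since the degree is $1$, there is some $B\in R(\tilde Z,\tilde\ba)$. Put $\beta=B\otimes\xi^{-1}$. Lemma \ref{lem:U3} gives $\ind(\beta)\le0$. We now compute this index directly.

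On $\partial\tilde Z$, the connection $B$ is trivial except on the two copies of $Q_1$ and the two copies of $Q_j$. Apply \eqref{eq:aps} to $\beta$ and to $\xi^{-1}$. Lemmas \ref{lem:top} and \ref{lem:J}(3) give
\begin{align*}
\sigma(\tilde Z;\beta)&=\sigma(\tilde Z;\beta)-2\sigma(\tilde Z;\xi^{-1})\\
&=-2\big(\rho(P;\alpha)+s(\zeta_1)\big)+2\big(\rho(P;\alpha)+s(\zeta_j)\big)=-24.
\end{align*}

Next, $H^0(\partial\tilde Z;\beta)=0$. We count the complex dimension of $H^1(\partial\tilde Z;\beta)$ using Lemmas \ref{lem:J}(2) and \ref{lem:top}. Each of the four copies of $Q_1$ and $Q_j$ contributes $2$. Each of the two connected sums in $\tilde Y_1$ contributes $2$. All the other pieces are acyclic, so the total is $12$.

As a real bundle, $\beta$ therefore has rank $4$, signature $-48$, and $h^1(\partial\tilde Z)=24$. Since $e(\tilde Z)=2$, formula \eqref{eq:ind} gives
\[
\ind(\beta)=-\tfrac12(4\cdot2-48)-\tfrac12\cdot24=8>0.
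\]
This contradiction proves Theorem \ref{thm:obs}, and with it Theorems \ref{thm:family} and \ref{thm:main}.
\end{proof}

\end{document}
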